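\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsthm, enumerate}
\usepackage[headings]{fullpage}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
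\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypothesis}{Hypothesis}
\newtheorem*{notation}{Notation}

\begin{document}

\begin{abstract}
We show that an Euler system, which ordinarily bounds Selmer groups from above, also proves the converse of the rank zero Bloch--Kato implication for a positive proportion of twists. We apply this to Beilinson--Flach elements. Under hypotheses on the prime $p$, if a Rankin--Selberg convolution has a non-zero central value after twisting by one character of order dividing $p$, then it has one after twisting by a positive proportion of them. This covers elliptic curves twisted by odd two-dimensional Artin representations which are not self-dual.
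\end{abstract}

\title[Euler systems and non-vanishing of twists]{Euler systems and the non-vanishing of twisted Rankin--Selberg $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Outline}

In \cite{LLZ}, Lei, Loeffler and Zerbes attached to two modular forms $f, g$ a family of Galois cohomology classes over cyclotomic fields, and in \cite{KLZ} Kings, Loeffler and Zerbes related these classes to critical values of $L(f,g,s)$. The outcome is an implication in one direction: if the $L$-value is non-zero, then a Selmer group is finite. The opposite implication is normally obtained from another source, such as Eisenstein congruences.

In this paper we obtain the opposite implication from the Euler system itself, for a positive proportion of twists, and we deduce a theorem about complex $L$-functions. Let $f, g$ have weights $k > l \ge 1$ with $k-l$ odd, let $s_0 = (k+l-1)/2$ be the central point, and let $p$ be a prime satisfying Assumption \ref{ass:fg}. Let $\cX$ be the group of Dirichlet characters with $\chi^p = 1$ whose conductor is prime to $p$ and to the levels, ordered by conductor. Our main result (Theorem \ref{thm:main}) is the following dichotomy:
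\begin{quote}
\emph{either $L(f, g\otimes\chi, s_0) = 0$ for every $\chi \in \cX$, or $L(f, g \otimes \chi, s_0) \ne 0$ for a set of $\chi \in \cX$ of positive lower density.}
\end{quote}
In particular, let $E/\QQ$ be an elliptic curve and $\rho$ an odd irreducible two-dimensional Artin representation which is not self-dual, for instance an icosahedral one. If $L(E,\rho,1) \neq 0$, then $L(E,\rho\otimes\chi,1) \ne 0$ for a positive proportion of $\chi \in \cX$, for every $p$ satisfying Assumption \ref{ass:E}. If moreover $p$ is large and $a_p(E) \ne \pm 1$, the proportion is $100\%$ (Theorem \ref{thm:artin}).

These families have about $X$ members of conductor up to about $X^4$. For $L$-functions of degree four, Radziwi{\l}{\l} and Yang \cite{RY} have found non-vanishing twists by analytic methods, with no control on the order of the character. For twists of fixed order there are two earlier $p$-adic approaches. Kriz and Nordentoft \cite{KN} (see also \cite{FN}) interpolate the twisted $L$-values of a modular form by a measure. This requires the Euler factors at primes dividing the conductor of $\chi$ to be $p$-adic units, so in general it reaches a set of characters of density zero. Alternatively one can combine Smith's theorems on Selmer groups of twists \cite{Smi1, Smi2} with a converse theorem, as has been done for quadratic twists of elliptic curves \cite{BT, OA1}. A converse theorem of Wan \cite{Wan} applies to many motives attached to unitary groups, but it assumes that $0$ and $1$ are not Hodge--Tate weights. This excludes $k - l = 1$, which is therefore the most interesting case of our result.

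Our observation is that one should interpolate the quotient of the Euler system by its algebraic counterpart, since the Euler factors cancel in this quotient. In \S\ref{sect:selmer} we recall the algebraic counterpart, which is the vector of maximal minors of a Selmer complex. In \S\ref{sect:div} we show that an Euler system is an integral multiple of this vector over each group ring (Theorem \ref{thm:div}). The multipliers form a measure $\lambda$, with no restriction on the Euler factors modulo $p$ (Theorem \ref{thm:measure}), and the converse theorem holds at every character where $\lambda$ does not vanish. We do not need $\lambda$ to be a unit, as the main conjecture would predict. A non-zero measure is already non-zero at a positive proportion of characters, and Smith's theorem applies to almost all of these. This gives a non-vanishing theorem for general Euler systems (Theorem \ref{thm:abstract}). We treat Beilinson--Flach elements in \S\ref{sect:RS}.

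\subsection*{What is not proved} The natural goal is the converse theorem for every twist, with no non-vanishing hypothesis, and we fall short of it. We do not exclude the first alternative of the dichotomy. We also say nothing about quadratic twists, or about residually self-dual convolutions.

\subsection*{Remark} Several of the tools are not ours. That Euler systems should lie in determinants of Selmer complexes is Kato's point of view, and results of this kind are due to Burns--Sano \cite{BS} and Kataoka \cite{Ka}, among others; for recent work on Euler system arguments see also \cite{HR}. We include a proof of Theorem \ref{thm:div} because we need both a local condition at $p$ and non-unit Euler factors. It uses Kolyvagin's choice of primes in the form given by Mazur and Rubin \cite{MR}, and patching along an ultrafilter as in \cite{Sch, Sw}. Limits of tame characters are used to prove integrality statements in \cite{OA2}. Lemma \ref{lem:syndetic} is a variant of a structure theorem of \cite{KN}, and the case in which $\lambda$ is a unit is close in spirit to \cite{GV}. The two deep inputs are the explicit reciprocity law of \cite{KLZ} and the distribution theorem of \cite{Smi2}.


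\section{Selmer complexes and Euler systems}
\label{sect:selmer}

\subsection{The Galois representation}

Let $p \ge 5$ be prime and $\Sigma$ a finite set of primes containing $p$. Let $T$ be a free $\Zp$-module of rank $d$ with a continuous action of $G_\QQ$ unramified outside $\Sigma$. Let $T^+ \subseteq T$ be a $\Zp$-direct summand stable under $G_{\Qp}$. We put
\[ T^- = T/T^+, \qquad W = \Hom(T, \Zp(1)), \qquad W^- = \Hom(T^+, \Zp(1)), \qquad V = T \otimes \Qp. \]
A bar denotes reduction modulo $p$, and $\Frob_\ell$ is an arithmetic Frobenius. Throughout \S\S\ref{sect:selmer}--\ref{sect:measure} we assume the following.

\begin{hypothesis}[$\operatorname{Hyp}(T)$]\mbox{~}
\begin{enumerate}[(i)]
\item $\bar T$ is absolutely irreducible.
\item There are $\sigma, \tau \in G_{\QQ(\mu_{p^\infty})}$ such that $\sigma$ acts on $T$ as $-1$ and $T/(\tau-1)T \cong \Zp$.
\item $H^0(\Qp, \bar T^-) = H^0(\Qp, \bar W^-) = 0$, and $H^0(\QQ_q, \bar W) = 0$ for $q \in \Sigma - \{p\}$.
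\item The $(-1)$-eigenspace of complex conjugation on $T$ has rank $1 + \rank T^-$.
\item For $\ell \notin \Sigma$, no eigenvalue of $\Frob_\ell$ on $V(-1)$ is a root of unity.
\end{enumerate}
\end{hypothesis}

\begin{notation}
Let $\cN$ be the set of square-free products of primes $\ell \notin \Sigma$ with $\ell \equiv 1 \bmod p$. For $m \in \cN$, let $G_m$ be the maximal $p$-quotient of $\Gal(\QQ(\mu_m)/\QQ)$ and let $A_m = \Zp[G_m]$. By a \emph{coefficient ring of level $m$} we mean a local $A_m$-algebra $A$, finite over $\Zp$, with residue field $\Fp$. We let $g \in G_\QQ$ act on $T_A = T \otimes A$ by $g \otimes [g]^{-1}$ and on $W_A = W \otimes A$ by $g \otimes [g]$. For $\ell \notin \Sigma$ at which $T_A$ is unramified, we put
\[ P_\ell = \det\nolimits_A \left(1 - \Frob_\ell \mid T_A(-1)\right) = \det\nolimits_A\left(1 - \Frob_\ell^{-1} \mid W_A\right).\]
\end{notation}

\subsection{Selmer complexes}

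Let $G_{\Sigma, m}$ be the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$, $m$ and $\infty$.

\begin{definition}
For a coefficient ring $A$ of level $m$, let
\begin{align*}
C_m(A) &= \Cone\Big(R\Gamma(G_{\Sigma,m}, T_A) \to R\Gamma(\Qp, T_A^-)\Big)[-1],\\
D_m(A) &= \Cone\Big(R\Gamma(G_{\Sigma,m}, W_A) \to R\Gamma(\Qp, W_A^-) \oplus \bigoplus_{\ell} R\Gamma(\QQ_\ell, W_A)\Big)[-1],
\end{align*}
where $\ell$ runs over $\Sigma - \{p\}$ and the primes dividing $m$.
\end{definition}

These complexes are perfect and commute with change of $A$, and Poitou--Tate duality gives
\begin{equation}\label{eq:duality}
D_m(A) \cong R\Hom_A(C_m(A), A)[-3];
\end{equation}
see \cite[Chapter 6]{Ne} and \cite[\S 1.6]{FK}. By (iii), $H^1(C_m(A))$ is the kernel of $H^1(G_{\Sigma,m}, T_A) \to H^1(\Qp, T_A^-)$. If $\ell$ is prime and $m\ell \in \cN$, there are exact triangles
\begin{align}
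C_m(A) &\to C_{m\ell}(A) \to \Big[T_A(-1) \xrightarrow{1 - \Frob_\ell} T_A(-1)\Big], \label{eq:triC}\\
D_{m\ell}(A) &\to D_m(A) \to \Big[W_A \xrightarrow{\Frob_\ell - 1} W_A\Big]. \label{eq:triD}
\end{align}
The last term of \eqref{eq:triC} lies in degrees $1,2$, and the map to it is restriction to inertia at $\ell$. The last term of \eqref{eq:triD} lies in degrees $0,1$, and the map to it evaluates a cocycle at $\Frob_\ell$.

\begin{proposition}\label{prop:shape}
The complex $C_m(A)$ is represented by $[A^{a+1} \to A^a]$ in degrees $1, 2$, where $a = \dim H^2(C_m(\Fp))$. The integer $a$ is bounded in terms of the number of prime factors of $m$.
\end{proposition}

\begin{proof}
The element $\sigma$ has no fixed vector in $\bar T$ or $\bar W$, so $C_m(\Fp)$ and $D_m(\Fp)$ have no cohomology in degrees $\le 0$. By \eqref{eq:duality} the cohomology of $C_m(\Fp)$ lies in degrees $1,2$. By (iv) and Tate's Euler characteristic formulae, $\dim H^1 - \dim H^2 = 1$. So a minimal free resolution has the stated form. By \eqref{eq:triC}, each prime factor of $m$ increases $a$ by at most $d$.
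\end{proof}

\subsection{Determinantal classes}

Let $B$ be a local ring and $C$ a complex represented by a map $M: B^{a+1} \to B^a$ in degrees $1,2$. The vector $v(M)$ of signed maximal minors of $M$ lies in $\ker M$.

\begin{definition}
We put $Z(C) = B \cdot v(M) \subseteq H^1(C)$. For a prime ideal $\fq$ of $B$ with residue field $\kappa(\fq)$, the \emph{corank} of $C$ at $\fq$ is $h(\fq) = \dim H^2(C \otimes \kappa(\fq))$.
\end{definition}

Every representative of $C$ is the direct sum of the minimal one and an identity map, so $Z(C)$ does not depend on $M$. Its formation commutes with base change. Note that $h(\fr) \le h(\fq)$ if $\fr \subseteq \fq$.

\begin{lemma}\label{lem:minors}\mbox{~}
\begin{enumerate}[(a)]
\item After inverting any coordinate of $v(M)$, the kernel of $M$ is generated by $v(M)$. In particular $Z(C_\fq) = H^1(C_\fq)$ if $h(\fq) = 0$.
\item If $B$ is a domain, then $Z(C) \ne 0$ if and only if $H^2(C)$ is torsion.
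\item Let $C \to C' \to [B^d \xrightarrow{F} B^d]$ be an exact triangle, with last term in degrees $1,2$. Then $H^1(C)$ injects into $H^1(C')$, and $Z(C') = \det(F) \, Z(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Cramer's rule. In (c), the complex $C'$ is represented by a block matrix $\left(\begin{smallmatrix} M & * \\ 0 & F\end{smallmatrix}\right)$. Deleting one of its first $a+1$ columns gives $\det(F)$ times a minor of $M$. The other maximal minors vanish, since the first $a+1$ columns are supported on $a$ rows.
\end{proof}

\subsection{Euler systems}

\begin{definition}\label{def:ES}
An \emph{Euler system} for $(T, T^+)$ is a family of classes $c_m \in H^1(C_m(A_m))$, for $m \in \cN$, such that the image of $c_{m\ell}$ in $H^1(C_{m\ell}(A_m))$ is $P_\ell \, c_m$ whenever $\ell$ is prime and $m\ell \in \cN$.
\end{definition}

By Shapiro's lemma this is the usual norm relation \cite[\S 7.1]{LLZ}, for classes over the maximal $p$-subextensions of the fields $\QQ(\mu_m)$ which vanish in the local cohomology of $T^-$. We fix an Euler system until the end of \S\ref{sect:measure}.

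\begin{theorem}\label{thm:div}
For every $m \in \cN$ we have $c_m \in Z(C_m(A_m))$.
\end{theorem}


\section{Divisibility over group rings}
\label{sect:div}

In this section we prove Theorem \ref{thm:div}. Until \S\ref{sect:conclusion}, we fix $m$ and a coefficient ring $A$ of level $m$ which is free over $\Zp$. We write $\fm_A$ for its maximal ideal.

\subsection{Auxiliary primes}

Fix a non-principal ultrafilter $\fU$ on the positive integers.

\begin{definition}
An \emph{auxiliary prime} $\bq$ is a sequence of primes $q_n \equiv 1 \bmod p^{2n}$, not in $\Sigma$ and not dividing $m$, together with surjections $G_{q_n} \to \ZZ/p^n$ and decomposition groups at the $q_n$.
\end{definition}

Let $Q = (\bq_1, \dots, \bq_r)$ be a list of auxiliary primes whose $n$-th terms are distinct for each $n$, and let $Q_n$ be the product of these terms. Put
\[ R = A[[x_1, \dots, x_r]], \qquad R_n = R/\big(p^n, (1+x_1)^{p^n} - 1, \dots, (1+x_r)^{p^n}-1\big).\]
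We make $R_n$ a coefficient ring of level $mQ_n$ by sending the generator of the $i$-th copy of $\ZZ/p^n$ to $1+x_i$.

The ring $R$ is compact and the kernels of $R \to R_n$ tend to zero. So any sequence of elements of the $R_n$ has a limit in $R$ along $\fU$, and limits respect sums and products. By Proposition \ref{prop:shape}, the minimal representatives of $C_{mQ_n}(R_n)$ and $D_{mQ_n}(R_n)$ have bounded rank. Taking limits of their matrices, and of the images of the $c_{mQ_n}$, we obtain complexes and a class
\[ C_Q = [R^{a+1} \to R^a], \qquad D_Q = [R^a \to R^{a+1}], \qquad c_Q \in H^1(C_Q). \]
Chain maps and homotopies between free complexes of bounded rank have limits as well. Hence \eqref{eq:duality} holds for $C_Q$ and $D_Q$. Likewise \eqref{eq:triC}, \eqref{eq:triD} and the norm relation hold for $\bq_i$ after setting $x_i = 0$, with an Euler factor $P_{\bq_i} \in R/(x_i)$. We write $h_Q$ for the corank of $C_Q$.

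\begin{definition}
The list $Q$ is \emph{admissible} if each $P_{\bq_i}$ has non-zero image in $\Fp[[x_1, \dots, x_{i-1}]]$, and $P_\ell$ is non-zero in $\Fp[[x_1, \dots, x_r]]$ for each $\ell \mid m$. It is \emph{generic} if moreover $h_Q(\fm_A R) = 0$.
\end{definition}

Since $R$ is flat over $A$, an element of $R - \fm_A R$ is a non-zero-divisor both in $R$ and in $R/pR$. We shall use this without further comment.

\begin{lemma}\label{lem:start}
There is an admissible list of length one.
\end{lemma}

\begin{proof}
The field $\QQ(\mu_p, \ell^{1/p} : \ell \mid m)$ is linearly disjoint over $\QQ(\mu_p)$ from any extension unramified at $m$. So we can choose $q_n$ with Frobenius $\sigma$ in $\QQ(T/p^nT, \mu_{p^{2n}})$ such that no prime $\ell \mid m$ is a $p$-th power modulo $q_n$. Then $P_{\bq_1} \equiv 2^d \bmod \fm_A$. For $\ell \mid m$, the element $P_\ell \in \Fp[[x_1]]$ is the value of a polynomial with constant term $1$ at $(1+x_1)^u$, for some $u \in \Zp^\times$, so it is non-zero.
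\end{proof}

\begin{lemma}\label{lem:descent}
Let $Q' = (Q, \bq)$, with ring $R' = R[[x]]$, and suppose that $P_\bq \notin \fm_A R$.
\begin{enumerate}[(a)]
\item We have $h_{Q'}(\fm_A R') \le h_Q(\fm_A R)$.
\item Let $\fq$ be a prime ideal of $R$. If $c_{Q'}$ lies in $Z(C_{Q'})$ after localizing at $(\fq, x)$, then $c_Q$ lies in $Z(C_Q)$ after localizing at $\fq$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:triC} we have $h_{Q'}(\fm_A R' + xR') = h_Q(\fm_A R)$, which gives (a). For (b), set $x = 0$. By Lemma \ref{lem:minors}(c) and the norm relation we get $P_\bq c_Q \in P_\bq Z(C_{Q})_\fq$. This holds inside a free $R_\fq$-module, so we may cancel $P_\bq$.
\end{proof}

\subsection{Cocycles}

Let $L_n$ be the compositum of $\QQ(T/p^nT, \mu_{p^{2n}})$ and the abelian field with group $G_{mQ_n}$. These two fields are ramified at disjoint sets of primes, so they are linearly disjoint. Choose $\sigma_n, \tau_n \in G_\QQ$ which agree with $\sigma, \tau$ on the first and are trivial on the second. Let
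\[ \cG = \prod\nolimits_\fU G_\QQ, \qquad \cH = \prod\nolimits_\fU G_{L_n}\]
be the ultraproducts, and write $\sigma, \tau \in \cG$ for the sequences $(\sigma_n), (\tau_n)$. Taking limits, $\cG$ acts on $T \otimes R$ and $W \otimes R$. The normal subgroup $\cH$ acts trivially, and $\sigma$ acts as $-1$ and is central modulo $\cH$.

Represent the quasi-isomorphisms from the minimal complexes to $C_{mQ_n}(R_n)$ and $D_{mQ_n}(R_n)$ by maps of cochain complexes. In degree one, these attach to $y \in R_n^{a+1}$ a continuous function $z_y: G_{\Sigma, mQ_n} \to T_{R_n}$. To $y' \in R_n^a$ they attach a continuous function $z_{y'}$ with values in $W_{R_n}$, together with local vectors $w_{\ell, y'}$. All of these are linear in $y$ or $y'$. Subtracting coboundaries, we arrange that the functions vanish at $\sigma_n$.

Now let $\fq$ be a prime ideal of $R$ with residue field $\kappa$. We take limits and extend scalars to $\kappa$. The failure of the cocycle identities is a linear function of the differential of $y$ or $y'$, and this persists in the limit. Hence classes $y \in H^1(C_Q \otimes \kappa)$ and $y' \in H^1(D_Q \otimes \kappa)$ give cocycles
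\[ z_y: \cG \to T_\kappa, \qquad z_{y'}: \cG \to W_\kappa \]
vanishing at $\sigma$. For $\ell \mid m$ or $\ell \in Q$, the restriction of $z_{y'}$ to the ultraproduct $\cG_\ell$ of the decomposition groups at $\ell$ is the coboundary of $w_{\ell, y'}$.

\begin{definition}
The prime ideal $\fq$ is \emph{clean} if $H^0(\cG_\ell, W_\kappa) = 0$ for all $\ell \mid m$ and all $\ell \in Q$.
\end{definition}

\begin{lemma}\label{lem:clean}
Let $Q$ be admissible. Then $\fm_A R$ is clean. If $A = \Zp[\psi]$ for a character $\psi$ of $G_m$ of conductor $m$, then every prime $\fq$ of height one not containing $p$ is clean.
\end{lemma}

\begin{proof}
If $x_i \notin \fq$, inertia at $\bq_i$ acts through a non-trivial character. If $x_i \in \fq$, then we are in the second case and $\fq = (x_i)$. So $P_{\bq_i} \ne 0$ in $\kappa$, and Frobenius has no fixed vector. At $\ell \mid m$ we have $P_\ell \neq 0$ in $\kappa$ in the first case, and inertia acts through a non-trivial character in the second.
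\end{proof}

\begin{lemma}\label{lem:detect}
If $y \ne 0$, then $z_y(\cH)$ spans $T_\kappa$. If $\fq$ is clean and $y' \ne 0$, then $z_{y'}(\cH)$ spans $W_\kappa$.
\end{lemma}

\begin{proof}
By (i) and Nakayama's lemma, the image of $\cG$ spans $\End_R(T \otimes R)$, and similarly for $W$. So $T_\kappa$ and $W_\kappa$ are irreducible. The spans in question are $\cG$-stable, so it suffices to show that they are non-zero.

A cocycle $z$ which vanishes on $\cH$ and at $\sigma$ is zero, since $z(g) = z(g\sigma) = z(\sigma g) = -z(g)$. The same holds at level $n$, with $G_{L_n}$ and $\sigma_n$. Together with (iii), this shows that a class in $H^1(D_{mQ_n}(\Fp)) = \Fp^a$ is zero if its cocycle vanishes on $G_{L_n}$ and its vectors $w_\ell$ vanish for $\ell \mid mQ_n$. So there are $\eta_{n,1}, \dots, \eta_{n,a} \in G_{L_n}$ such that the $R_n$-linear map
\[ y' \mapsto \Big( \big(z_{y'}(\eta_{n,j})\big)_{j}, \ (w_{\ell, y'})_{\ell \mid mQ_n} \Big)\]
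is injective modulo the maximal ideal. The same is true of its limit, which is therefore a split injection over $R$ and remains injective over $\kappa$.

Now suppose $y' \in H^1(D_Q \otimes \kappa)$ has $z_{y'}(\cH) = 0$. Then $z_{y'} = 0$, so $w_{\ell, y'}$ is fixed by $\cG_\ell$, and it vanishes because $\fq$ is clean. Hence $y' = 0$. The argument for $y$ is the same, without the local vectors.
\end{proof}

\subsection{Lowering the corank}

Let $Q$ be admissible, let $\fq$ be a clean prime with $h = h_Q(\fq) \ge 1$, and let $y \in H^1(C_Q \otimes \kappa)$ be non-zero. We construct a longer list from these data.

By \eqref{eq:duality} the space $H^1(D_Q \otimes \kappa)$ has dimension $h$; choose a non-zero $y'$ in it. By (ii), the subspaces $(\tau-1)T_\kappa$ and $(\tau-1)W_\kappa$ are hyperplanes. There is an element $g = \tau\eta$, with $\eta \in \cH$, such that
\begin{equation}\label{eq:choice}
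z_y(g) \notin (\tau-1)T_\kappa, \qquad z_{y'}(g) \notin (\tau-1)W_\kappa.
\end{equation}
Indeed, $z_y(\tau\eta) \equiv z_y(\tau) + z_y(\eta)$ modulo $(\tau - 1)T_\kappa$, and similarly for $y'$. By Lemma \ref{lem:detect}, each condition fails on at most one coset of the kernel of a non-zero homomorphism $\cH \to \kappa$. Such a kernel has index greater than $2$, so these two cosets do not cover $\cH$.

Write $g = (g_n)$ with $g_n \in \tau_n G_{L_n}$. Let $L_n' \supseteq L_n$ be a finite Galois extension of $\QQ$, unramified outside $\Sigma$ and $mQ_n$, through which all the functions $z$ at level $n$ factor. Choose a new prime $q_n'$ with Frobenius $\sigma_n$ in $L_n$. The field with group $G_{q_n'}$ is linearly disjoint from $L_n'$. So we can choose a second new prime $q_n$ whose Frobenius is $g_n$ in $L_n'$ and maps to $1$ under $G_{q_n'} \to \ZZ/p^n$. Put
\[ Q' = (Q, \bq', \bq), \qquad R' = R[[t,x]], \qquad \fQ = (\fq, t, x), \qquad S = R'_\fQ,\]
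where $t$ is the variable of $\bq'$ and $x$ is that of $\bq$. Then $P_{\bq'} = 2^d$ in $R$, and
\[ P := P_\bq = \det\left(1 - (1+t)^{-1}\tau \mid T\right) \in t\Zp[[t]]\]
is non-zero modulo $p$. So $Q'$ is admissible, and it is generic if $Q$ is, by Lemma \ref{lem:descent}(a).

\begin{lemma}\label{lem:row}
We have $h_{Q'}(\fQ) = h$. Let $N: S^{h+1} \to S^h$ be a minimal representative of $C_{Q'} \otimes S$. Then there are linear forms $s, u: S^{h+1} \to S$ and $e: S^h \to S$ with
\begin{equation}\label{eq:row}
P s - x u = e \circ N,
\end{equation}
which have the following meaning over any $S/(t,x)$-algebra. On $H^1$, the form $s$ is restriction to inertia at $\bq$. On classes coming from $C_Q$, the form $u$ is the value of the cocycle at $g$, modulo the image of $\tau - 1$.
\end{lemma}

\begin{proof}
We apply \eqref{eq:triD} over $\kappa$. The prime $\bq'$ contributes an acyclic complex, so we obtain an exact sequence
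\[ 0 \to W_\kappa^{\tau = 1} \to H^1(D_{Q'} \otimes \kappa) \to H^1(D_Q \otimes \kappa) \to W_\kappa/(\tau-1)W_\kappa.\]
The last map is surjective by \eqref{eq:choice}. Hence $h_{Q'}(\fQ) = 1 + (h-1)$.

The module $T_{R'_n}$ is killed by $p^n$, and a generator of tame inertia at $q_n$ acts on it by $1+x$, which has order dividing $p^n$. Since $q_n \equiv 1 \bmod p^{2n}$, we have $\sum_{i=0}^{q_n - 1}(1+x)^i = 1$ in $R_n'$. So the local cohomology at $q_n$ is computed by the Koszul complex of the commuting operators $x$ and $(1+t)^{-1}\tau - 1$ on $T_{R_n'}$. By (ii), row and column operations over $\Zp[[t]]$ turn the second operator into $\operatorname{diag}(1, \dots, 1, P)$. Thus the limit of the local complexes is represented by
\[ R' \xrightarrow{\ 1 \mapsto (x, P)\ } R' \oplus R' \xrightarrow{\ (s,u) \mapsto Ps - xu\ } R',\]
where $s$ and $u$ are the inertia and Frobenius coordinates. Localization at $\bq$ is represented over $S$ by a chain map from $[S^{h+1} \to S^h]$ to this complex. Its components are the required forms.
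\end{proof}

By \eqref{eq:choice} the form $u$ is non-zero on the image of $y$. So there is $y_1 \in S^{h+1}$ with $u(y_1) \in S^\times$. Put
\[ \phi = P s(y_1) - x u(y_1) \in (t,x)S.\]
Modulo $(\fq, t)$, this is a unit multiple of $x$. Suppose that $\fr \subseteq \fQ$ is a prime with $h_{Q'}(\fr) = h$. Then $N \equiv 0 \bmod \fr S$, so \eqref{eq:row} gives
\begin{equation}\label{eq:bad}
Ps \equiv xu \pmod{\fr S}, \qquad \phi \in \fr S.
\end{equation}

\begin{proposition}\label{prop:generic}
There is a generic list.
\end{proposition}

\begin{proof}
Start from Lemma \ref{lem:start}. If $h = h_Q(\fm_A R) \ge 1$, apply the construction with $\fq = \fm_A R$ and any $y \ne 0$. The prime $\fr = \fm_A R'$ is contained in $(\fq, t)$, so $\phi \notin \fr S$. By \eqref{eq:bad} we have $h_{Q'}(\fm_A R') < h$, and we repeat.
\end{proof}

\begin{proposition}\label{prop:nopole}
Let $A = \Zp[\psi]$, where $\psi$ has conductor $m$. Let $Q$ be generic, and let $\fq$ be a prime of $R$ of height one not containing $p$. Then $c_Q \in Z(C_Q)_\fq$.
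\end{proposition}

\begin{proof}
We argue by induction on $h = h_Q(\fq)$, for all $Q$ and $\fq$ at once. The case $h = 0$ is Lemma \ref{lem:minors}(a).

Let $h \ge 1$ and $K = \Frac R$. Since $Q$ is generic, $H^2(C_Q \otimes K) = 0$. The ring $R_\fq$ is a discrete valuation ring, so $H^1(C_Q)_\fq$ is generated by a primitive vector $v^\circ \in R_\fq^{a+1}$. We apply the construction with $y$ the reduction of $v^\circ$. The ring $S$ is regular local, and $p$ is invertible in it.

We claim that $h_{Q'}(\fr) < h$ for every prime $\fr$ of $S$ of height one. Suppose not. The element $\phi$ is part of a regular system of parameters, so \eqref{eq:bad} gives $\fr = (\phi) \subseteq \fz := (t,x)$. Thus $N \equiv 0 \bmod \fz$. The residue field of $\fz$ is $K$, so $H^1(C_{Q'} \otimes K) = K^{h+1}$. On the other hand, \eqref{eq:triC} gives an exact sequence
\[ 0 \to K v^\circ \to H^1(C_{Q'} \otimes K) \xrightarrow{\ s\ } K \to 0,\]
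and $u(v^\circ) \ne 0$ by \eqref{eq:choice}. Hence $h = 1$, and the determinant of $(s,u): S^2 \to S^2$ is not in $\fz$. So $s$ and $u$ are linearly independent modulo $\fr$. Now \eqref{eq:bad} forces $P, x \in \fr$, which is impossible for a prime of height one. This proves the claim.

Let $v \ne 0$ generate $Z(C_{Q'})$, and write $c_{Q'} = \lambda v$ with $\lambda \in \Frac S$. By the claim and the inductive hypothesis, $\lambda \in S_\fr$ for all $\fr$ of height one. As $S$ is normal, $\lambda \in S$. We conclude by applying Lemma \ref{lem:descent}(b) twice.
\end{proof}

\subsection{Conclusion of the proof}
\label{sect:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Take $A = A_m$, and choose a generic list $Q$ by Proposition \ref{prop:generic}. Let $v$ be the vector of minors of $C_Q$. Some coordinate $v_i$ is not in $\fm_A R$, and by Lemma \ref{lem:minors}(a) we have $c_Q = \lambda v$ with $\lambda \in v_i^{-1}R$.

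Let $\psi$ be a character of $G_m$, of conductor $m'$, and put $R^\psi = \Zp[\psi][[x_1, \dots, x_r]]$. For $\ell \mid m/m'$, the factor $P_\ell \in R^\psi$ is non-zero modulo the maximal ideal of $\Zp[\psi]$. So \eqref{eq:triC} shows that $Q$ is also generic for the coefficient ring $\Zp[\psi]$ of level $m'$. Passing from level $m'$ to level $m$ multiplies both the Euler system class and the module $Z$ by $\prod_{\ell \mid m/m'} P_\ell$. Hence Proposition \ref{prop:nopole} shows that the image of $\lambda$ in $\Frac R^\psi$ is regular at each height one prime not containing $p$. It therefore lies in $R^\psi[1/p]$.

The ring $R[1/p]$ is the product of the $R^\psi[1/p]$ over Galois orbits of characters, so $\lambda \in R[1/p]$. Since $v_i\lambda \in R$ and $v_i$ is a non-zero-divisor modulo $p$, we get $\lambda \in R$. Thus $c_Q \in Z(C_Q)$. Finally we remove the members of $Q$ in reverse order, using Lemma \ref{lem:descent}(b) at the maximal ideal.
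\end{proof}


\section{The defect measure}
\label{sect:measure}

\subsection{Construction}

For a character $\chi$ of $p$-power order and conductor $m \in \cN$, let $C_\chi = C_m(\Zp[\chi])$, and let $c_\chi \in H^1(C_\chi)$ be the image of $c_m$.

\begin{theorem}\label{thm:measure}
There is an element $\lambda \in \varprojlim_{m} A_m$ such that, for every such $\chi$,
\[ \Zp[\chi] \cdot c_\chi = \lambda(\chi) \cdot Z(C_\chi).\]
If $c_1 \notin pH^1(C_1(\Zp))$, then $\lambda$ is a unit.
\end{theorem}

\begin{proof}
Let $\ell_1, \ell_2, \dots$ be the primes in $\cN$, and put $m_i = \ell_1 \cdots \ell_i$. We choose generators $v^{(i)}$ of $Z(C_{m_i}(A_{m_i}))$ such that $v^{(i+1)}$ maps to $P_{\ell_{i+1}} v^{(i)}$. This is possible by Lemma \ref{lem:minors}(c), because two generators of a cyclic module over a local ring differ by a unit, and units of $A_{m_i}$ lift to $A_{m_{i+1}}$.

The set $\Lambda_i = \{ \lambda \in A_{m_i} : c_{m_i} = \lambda v^{(i)}\}$ is compact, and it is non-empty by Theorem \ref{thm:div}. By (v), the element $P_{\ell_{i+1}}$ is a non-zero-divisor in $A_{m_i}$. Cancelling it from the norm relation, we see that $\Lambda_{i+1}$ maps into $\Lambda_i$. Take any $\lambda \in \varprojlim \Lambda_i$. Given $\chi$, choose $i$ such that its conductor $m$ divides $m_i$, specialize at $\chi$, and cancel the non-zero factors $P_\ell$ for $\ell \mid m_i/m$. This gives the formula.

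If $c_1$ is not divisible by $p$, then $\lambda(1) \in \Zp^\times$. So $\lambda$ is a unit in each of the local rings $A_m$.
\end{proof}

We call $\lambda$ a \emph{defect measure} of the Euler system.

\subsection{Zeros of measures}

Let $\cX$ be the group of characters $\chi$ with $\chi^p = 1$ and conductor prime to $\Sigma$; these conductors lie in $\cN$. The number of $\chi \in \cX$ of conductor at most $X$ is asymptotic to a positive multiple of $X$. This follows from Ikehara's theorem, on comparing $\prod_{\ell \in \cN} (1 + (p-1)\ell^{-s})$ with the zeta function of $\QQ(\mu_p)$. Densities in $\cX$ always refer to the ordering by conductor.

\begin{lemma}\label{lem:syndetic}
Let $\lambda \in \varprojlim A_m$, and suppose that $\lambda(\chi) \ne 0$ for some $\chi \in \cX$. Then there is a constant $b$ such that $\{\chi \in \cX : \ord_p \lambda(\chi) \le b\}$ has positive lower density.
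\end{lemma}

\begin{proof}
The image of $\lambda$ in $\Zp[[\cX^\vee]]$ is non-zero, so it equals $p^\mu \lambda_0$ with $\lambda_0 \not\equiv 0 \bmod p$. Choose a finite subgroup $J \subset \cX$ such that $\lambda_0$ has non-zero image in $\Fp[J^\vee]$.

Given $\chi \in \cX$, twist $\lambda_0$ by $\chi$ and project it to $\Zp[\zeta_p][J^\vee]$. The result is congruent to the image of $\lambda_0$ modulo $\zeta_p - 1$, so one of its coefficients is a unit. These coefficients are
\[ \frac{1}{\# J}\sum_{\psi \in J} \psi(\gamma)^{-1} \lambda_0(\chi\psi), \qquad \gamma \in J^\vee.\]
Hence the coset $\chi J$ contains a character $\chi'$ with $\ord_p \lambda(\chi') \le b := \mu + \ord_p \# J$.

Let $m_0$ be the least common multiple of the conductors of the members of $J$. The map $\chi \mapsto \chi'$ is at most $\# J$-to-one, and it multiplies conductors by at most $m_0$. So its image has lower density at least $1/(m_0 \cdot \# J)$.
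\end{proof}

\subsection{Selmer groups of twists}

For $\chi$ as in Theorem \ref{thm:measure}, put $V_\chi = T_{\Zp[\chi]} \otimes \Qp$. Let $U \subseteq V$ be a subspace stable under $G_{\Qp}$.

\begin{definition}
Let $\Sel_U(\chi) \subseteq H^1(\QQ, V_\chi)$ be the space of classes which are unramified away from $p$ and vanish in $H^1(\Qp, (V/U)_\chi)$. Let $\Sel_U^\perp(\chi) \subseteq H^1(\QQ, V_\chi^*(1))$ be the Selmer group for the orthogonal local conditions.
\end{definition}

If $\ell \ne p$ lies in $\Sigma$ or divides the conductor of $\chi$, then $H^0(\QQ_\ell, V_\chi^*(1)) = 0$. So at such $\ell$ the unramified condition is the zero condition for $V_\chi^*(1)$, and is no condition for $V_\chi$. Hence, for $V^+ = T^+ \otimes \Qp$,
\begin{equation}\label{eq:SelC}
\Sel_{V^+}(\chi) = H^1(C_\chi) \otimes \Qp, \qquad \Sel_{V^+}^\perp(\chi) = \left(H^2(C_\chi) \otimes \Qp\right)^*.
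\end{equation}
The same applies to any $U$ for which $(V/U)_\chi$ and $U_\chi^*(1)$ have no $G_{\Qp}$-invariants. For such $U$, the Euler characteristic formulae give
\begin{equation}\label{eq:index}
\dim \Sel_U(\chi) - \dim \Sel_U^\perp(\chi) = 1 + \rank T^- - \dim V/U.
\end{equation}

\begin{hypothesis}[$\operatorname{Hyp}(\bar T)$]
The restriction of $\bar T$ to $G_{\QQ(\mu_p)}$ is absolutely irreducible and is not isomorphic to its dual.
\end{hypothesis}

\begin{theorem}[Smith]\label{thm:smith}
Assume $\operatorname{Hyp}(\bar T)$, and fix $U$. For a set of $\chi \in \cX$ of density one, at least one of $\Sel_U(\chi)$ and $\Sel_U^\perp(\chi)$ is zero.
\end{theorem}

\begin{proof}
This is contained in the non-alternating case of \cite[Theorem 2.14]{Smi2}, which rests on \cite{Smi1}. The twistable module is $(V/T) \otimes \Zp[\zeta_p]$, whose $(\zeta_p-1)$-torsion is $\bar T$. Its local conditions are the images of the subspaces above, which are divisible and depend only on the local components of $\chi$. By $\operatorname{Hyp}(\bar T)$, the module $\bar T$ has no non-zero proper submodules, only scalar endomorphisms, and no non-zero map to $\bar W$. The element $\sigma$ acts on it without fixed vectors.

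For each choice of local components at the finitely many distinguished places, the cited theorem says that the successive Selmer ranks have the limiting distribution of the kernel dimensions of a sequence of uniformly random matrices over $\Fp$. With probability one these dimensions reach the least value allowed by duality, which is the assertion.
\end{proof}

\subsection{Non-vanishing of Euler systems}

\begin{theorem}\label{thm:abstract}
Assume $\operatorname{Hyp}(T)$ and $\operatorname{Hyp}(\bar T)$. If $c_\chi \ne 0$ for one $\chi \in \cX$, then $c_\chi \ne 0$ for a set of $\chi \in \cX$ of positive lower density. If $c_1$ is not divisible by $p$, this set has density one.
\end{theorem}

\begin{proof}
For $U = V^+$ the difference \eqref{eq:index} is $1$. So Theorem \ref{thm:smith} gives $\Sel_{V^+}^\perp(\chi) = 0$ on a set of density one. On this set $Z(C_\chi) \neq 0$, by \eqref{eq:SelC} and Lemma \ref{lem:minors}(b). Now apply Theorem \ref{thm:measure} and Lemma \ref{lem:syndetic}.
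\end{proof}


\section{Rankin--Selberg convolutions}
\label{sect:RS}

\subsection{The Euler system}

Let $f, g$ be cuspidal newforms of weights $k > l \ge 1$, with $k - l$ odd. We assume that their levels $N_f, N_g$ are coprime and that $N = N_fN_g \ge 5$. Put $s_0 = (k+l-1)/2$. Let $p \ge 7$ be a prime not dividing $N$, and let $\Sigma$ be the set of primes dividing $Np$.

We suppose given an embedding of the field of coefficients of $f$ and $g$ into $\Qp$, under which their Hecke polynomials at $p$ have unit roots $\alpha_f, \alpha_g \in \Zp^\times$. Let $T_f$ be a lattice in the Galois representation on which $\Frob_\ell$ has trace $a_\ell(f)$. Let $T_f^-$ be its unramified $G_{\Qp}$-quotient with Frobenius eigenvalue $\alpha_f$, and let $T_f^+$ be the kernel of $T_f \to T_f^-$. We use the same notation for $g$. Put
\[ T = (T_f \otimes T_g)(1-s_0), \qquad T^- = (T_f^- \otimes T_g^-)(1-s_0), \qquad U = (T_f^+ \otimes T_g)(1-s_0) \otimes \Qp.\]
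Thus $U \subset V^+ \subset V$ have dimensions $2, 3, 4$.

\begin{assumption}\label{ass:fg}
In addition to the above, we assume:
\begin{enumerate}[(a)]
\item $f$ and $g$ are $p$-distinguished, that is, $\bar T_f^+ \not\cong \bar T_f^-$ and $\bar T_g^+ \not\cong \bar T_g^-$;
\item $T$ satisfies $\operatorname{Hyp}(\bar T)$ and parts (ii) and (iii) of $\operatorname{Hyp}(T)$.
\end{enumerate}
\end{assumption}

Part (i) of $\operatorname{Hyp}(T)$ follows from $\operatorname{Hyp}(\bar T)$. Part (iv) holds because $T_f$ is odd, and part (v) holds because $V$ is pure of weight $-1$. Purity of the crystalline Frobenius shows that \eqref{eq:index} applies to $U$, with difference $0$. The space $\Sel_U(\chi)$ is the Bloch--Kato Selmer group of $V_\chi$.

\begin{theorem}[Kings--Loeffler--Zerbes]\label{thm:KLZ}
There is an Euler system for $(T, T^+)$ with the following property. For each character $\chi$ of $p$-power order with conductor in $\cN$, the image of $c_\chi$ in $H^1(\Qp, (V/U)_\chi)$ is non-zero if and only if $L(f, g \otimes \chi^{-1}, s_0) \ne 0$.
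\end{theorem}

\begin{proof}
We explain how this is read off from \cite{KLZ}. For the auxiliary integer $c$ in the construction we take a prime with $c \equiv 1 \bmod 6N$ and $c \equiv -1 \bmod p$; it divides no member of $\cN$. Theorem 8.1.4 of \emph{op.cit.} gives an Euler system for the Hida families through $f$ and $g$, and Proposition 8.1.7 gives the local condition at $p$. We specialize it at $(f, g, s_0)$ and corestrict to $p$-subextensions.

For $\chi = 1$, the explicit reciprocity law \cite[Theorem 10.2.2]{KLZ} and the interpolation formula \cite[Theorem 2.7.4]{KLZ} express the dual exponential of the image of $c_1$ in the line $H^1(\Qp, V^+/U)$ as a multiple of $L(f,g,s_0)$. (See \S\S 11.6--11.7 of \emph{op.cit.}, which include the case $l = 1$.) The multiplier is non-zero. Indeed, the Euler factors at $p$ which could vanish have the form $1 - \xi$ with $|\xi| = p^{\pm 1/2}$, and the factor involving $c$ is $c^2 - c\zeta$ for a root of unity $\zeta$. There are no imprimitive factors, since the levels are coprime.

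Now let $\chi$ have conductor $m$. By \cite[Definition 2.7.3]{LLZ}, the Beilinson--Flach elements of tame conductor $m$ and level $N$ are the images of those of tame conductor $1$ and level $m^2N$ under the maps $(z,z') \mapsto (z, z' + j/m)$. This holds at all $p$-power levels, and hence in Hida families. The $\chi$-weighted sum of the translations by $j/m$ is the twisting operator, which identifies the Galois representation of $g \otimes \chi^{-1}$ with the twist of that of $g$. The modification which produces the exact norm relations changes primitive $\chi$-components only by roots of unity \cite[Lemmas 7.3.2, 7.3.4]{LLZ}. So $c_\chi$ is a non-zero multiple of the bottom class for the pair $(f, g \otimes \chi^{-1})$, to which the previous paragraph applies.
\end{proof}

\subsection{The converse theorem and its consequences}

Let $\lambda$ be a defect measure of this Euler system.

\begin{proposition}\label{prop:converse}
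If $\lambda(\chi) \ne 0$ and $\Sel_U(\chi) = 0$, then $L(f, g \otimes \chi^{-1}, s_0) \ne 0$.
\end{proposition}

\begin{proof}
By \eqref{eq:index} we have $\Sel_U^\perp(\chi) = 0$. This space contains $\Sel_{V^+}^\perp(\chi)$, so $H^2(C_\chi)$ is torsion by \eqref{eq:SelC}, and $Z(C_\chi) \ne 0$. By Theorem \ref{thm:measure}, the class $c_\chi$ is a non-zero element of $\Sel_{V^+}(\chi)$. It does not lie in $\Sel_U(\chi)$, so its image in $H^1(\Qp, (V/U)_\chi)$ is non-zero. We conclude by Theorem \ref{thm:KLZ}.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass:fg} holds.
\begin{enumerate}
\item If $L(f, g \otimes \chi, s_0) \neq 0$ for one $\chi \in \cX$, then this holds for a set of $\chi \in \cX$ of positive lower density.
\item If $c_1$ is not divisible by $p$, then it holds for a set of $\chi \in \cX$ of density one.
\end{enumerate}
\end{theorem}

\begin{proof}
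In case (1), Theorems \ref{thm:KLZ} and \ref{thm:measure} show that $\lambda$ is non-zero at some member of $\cX$. By Lemma \ref{lem:syndetic} it is non-zero on a set of positive lower density. In case (2) it is non-zero everywhere. By Theorem \ref{thm:smith} and \eqref{eq:index}, we have $\Sel_U(\chi) = 0$ outside a set of density zero. Now apply Proposition \ref{prop:converse}, and note that $\chi \mapsto \chi^{-1}$ preserves conductors.
\end{proof}

\begin{remark}
Suppose that finitely many pairs $(f_i, g_i)$ satisfy Assumption \ref{ass:fg} at the same $p$, and that their untwisted central values are non-zero. The product of their defect measures is then non-zero at the trivial character. So the same proof shows that their twisted central values are \emph{simultaneously} non-zero for a positive proportion of $\chi$.
\end{remark}

\subsection{Artin twists of elliptic curves}

Let $E/\QQ$ be an elliptic curve. Let $\rho$ be an odd irreducible two-dimensional Artin representation of $G_\QQ$ with $\rho \not\cong \rho^*$, whose conductor $N_\rho$ is prime to the conductor $N_E$ of $E$.

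\begin{assumption}\label{ass:E}
The prime $p \ge 7$ does not divide $N_EN_\rho$ or the order of the image of $\rho$, and:
\begin{enumerate}[(a)]
\item $E$ is ordinary at $p$, and $G_\QQ \to \operatorname{Aut}(T_pE)$ is surjective;
\item $\rho$ is realized over $\Zp$, and $\rho(\Frob_p)$ has distinct eigenvalues $\gamma, \delta \in \Zp^\times$;
\item $a_p(E) \not\equiv \gamma^{\pm 1}, \delta^{\pm 1} \bmod p$;
\item $H^0(\QQ_q, E[p] \otimes \bar\rho^*) = 0$ for each prime $q \mid N_EN_\rho$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:artin}
Suppose that $L(E, \rho, 1) \ne 0$. For each $p$ satisfying Assumption \ref{ass:E}, we have $L(E, \rho\otimes\chi, 1) \ne 0$ for a set of $\chi \in \cX$ of positive lower density. For all but finitely many such $p$ with $a_p(E) \ne \pm 1$, this set has density one.
\end{theorem}

\begin{proof}
By \cite{BCDT} and \cite{KW} there are newforms $f, g$ of weights $2, 1$ with $T_f = T_pE$ and $T_g = \rho$. Thus $s_0 = 1$ and $T = T_pE \otimes \rho$. We check Assumption \ref{ass:fg}. Both forms are $p$-distinguished, by (a) and (b).

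Every non-trivial finite quotient of $\SL_2(\Zp)$ has order divisible by $p$, and $\rho$ is unramified at $p$. So Goursat's lemma shows that $G_{\QQ(\mu_{p^\infty})}$ maps onto $\SL_2(\Zp) \times \operatorname{im}(\rho)$. We may therefore take
\[ \sigma = (-1, 1), \qquad \tau = \left( \left(\begin{smallmatrix} 1 & 1 \\ 0 & 1\end{smallmatrix}\right), \left(\begin{smallmatrix} 1 & 0 \\ 0 & -1\end{smallmatrix}\right)\right),\]
where the last matrix is the image of complex conjugation under $\rho$. This gives part (ii) of $\operatorname{Hyp}(T)$. Since $\operatorname{im}(\rho)$ has order prime to $p$, the representation $\bar\rho$ is absolutely irreducible and not self-dual, and $\operatorname{Hyp}(\bar T)$ follows.

Take $\alpha_g = \gamma$. Frobenius acts on $\bar T^-$ by $a_p(E)\gamma$. The module $\bar W^-$ has one ramified constituent, and two unramified ones with eigenvalues $a_p(E)\gamma^{-1}$ and $a_p(E)\delta^{-1}$. So (c) and (d) give part (iii). The first assertion now follows from Theorem \ref{thm:main}(1).

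For the second, we show that $c_1$ is not divisible by $p$. Put $\alpha = \alpha_f$. By the Hasse bound, $a_p(E) \ne \pm 1$ implies $\alpha^2 \not\equiv 1 \bmod p$. So the ordinary stabilization of $f$ is not congruent to a $p$-new form of weight $2$ on $\Gamma_1(N_E) \cap \Gamma_0(p)$. For large $p$, the form $f$ is not congruent to another newform of weight $2$ and level dividing $N_E$ either. Hence its Hida family has trivial congruence ideal.

The residual character of $V^+/U$ is unramified, and non-trivial by (c), so its local $H^0$ and $H^2$ vanish. It follows that the regulator map in \cite[Theorem 10.2.2]{KLZ} specializes to an integral linear form on $H^1(C_1(\Zp))$. Up to a constant which is a unit for large $p$, its value on $c_1$ is
\[ (c^2 - c) \cdot \frac{(1 - \alpha^{-1}\gamma^{-1})(1 - \alpha^{-1}\delta^{-1})(1 - \alpha^{-1}\gamma)(1 - \alpha^{-1}\delta)}{(1 - \alpha^{-2})(1 - p\alpha^{-2})} \cdot \frac{L(f,g,1)}{\pi^2 \langle f, f\rangle}.\]
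The first factor is congruent to $2$ modulo $p$, and the second is a unit by (c). The third is a non-zero algebraic number independent of $p$. So for large $p$ the value is a unit, and Theorem \ref{thm:main}(2) applies.
\end{proof}

\begin{remark}
For the characters produced by the proof, the Bloch--Kato Selmer group vanishes together with the corresponding isotypic part of the Mordell--Weil group. So the rank part of the Birch--Swinnerton-Dyer conjecture holds for these twists.
\end{remark}


\begin{thebibliography}{BCDT}

\bibitem[BCDT]{BCDT} C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On the modularity of elliptic curves over $\QQ$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[BS]{BS} D.~Burns and T.~Sano, \emph{On the theory of higher rank Euler, Kolyvagin and Stark systems}, Int. Math. Res. Not. (2021).

\bibitem[BT]{BT} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

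\bibitem[FK]{FK} T.~Fukaya and K.~Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Proc. St. Petersburg Math. Soc. \textbf{12} (2006).

\bibitem[FN]{FN} M.~Fischer and A.~C.~Nordentoft, \emph{Diophantine rank stability and non-vanishing of $L$-functions}, arXiv:2606.31646.

\bibitem[GV]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000).

\bibitem[HR]{HR} \emph{Higher-rank Euler system arguments without big-image hypotheses}, preprint, arXiv:2612.43967.

\bibitem[Ka]{Ka} T.~Kataoka, \emph{Stark systems and equivariant main conjectures}, Osaka J. Math. \textbf{59} (2022).

\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. \textbf{5} (2017).

\bibitem[KN]{KN} D.~Kriz and A.~C.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

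\bibitem[KW]{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I), (II)}, Invent. Math. \textbf{178} (2009).

\bibitem[LLZ]{LLZ} A.~Lei, D.~Loeffler and S.~L.~Zerbes, \emph{Euler systems for Rankin--Selberg convolutions of modular forms}, Ann. of Math. \textbf{180} (2014).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem[Ne]{Ne} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[OA1]{OA1} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[OA2]{OA2} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[RY]{RY} M.~Radziwi{\l}{\l} and L.~Yang, \emph{Non-vanishing of twists of $\GL_4(\mathbb{A}_\QQ)$ $L$-functions}, arXiv:2304.09171.

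\bibitem[Sch]{Sch} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[Smi1]{Smi1} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem[Smi2]{Smi2} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Wan]{Wan} X.~Wan, \emph{Iwasawa theory for $\mathrm{U}(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.

\end{thebibliography}

\end{document}
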